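# Non-round balls in the sphere for Serrin's overdetermined problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruiz, Sicbaldi and Wu found contractible domains of $\mathbb S^d$, other than geodesic balls, on which the overdetermined problem for $-\varepsilon\Delta u+u-u^p=0$ has a positive solution. Their exponent is subcritical and their domains fill almost the whole sphere. We remove both restrictions: such domains exist for every $p>1$, near every geodesic ball larger than a hemisphere. We then construct non-round contractible domains for Serrin's original equation $-\Delta u=1$, and for the first Dirichlet eigenfunction, in every dimension $d\ge3$. The range of radii in the first result and the range of dimensions in the second are optimal.

## 1. Introduction

We study domains $\Omega\subset\mathbb S^d$ on which one can solve
$$\Delta u+f(u)=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=\text{const}\ \text{ on }\partial\Omega. \tag{1}$$
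We call $\Omega$ a *non-round ball* if $\overline\Omega$ is diffeomorphic to the closed $d$-ball but $\Omega$ is not a geodesic ball. We write $B_R$ for a geodesic ball of radius $R$.

### Known results

- Kumaresan and Prajapat [KP] extended Serrin's theorem [Se]: if $\overline\Omega$ lies in an open hemisphere and (1) is solvable, then $\Omega$ is a geodesic ball.
- Espinar and Mazet [EM] proved that (1) has no solution on a non-round ball of $\mathbb S^2$ if $f\in C^1$ satisfies $f(s)>0$ and $f(s)\ge sf'(s)$ for $s>0$.
- Ruiz, Sicbaldi and Wu [RSW] solved (1) on non-round balls for $f(u)=(u^p-u)/\varepsilon$, where $1<p<\frac{d+2}{d-2}$ ($p>1$ if $d=2$), for some small values of $\varepsilon$. Their domains are perturbations of the complement of a small ball. To my knowledge these were the only known non-round contractible examples.
- For $f\equiv1$ and $f(u)=\lambda u$, examples other than geodesic balls appear in [Sh, FMW1, BS, HKM]. They are not contractible. The contractible examples of [CF] carry sign-changing solutions.

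Bisterzo and Sakaguchi [BS, Question 5] ask whether, for $f\equiv 1$, a domain that supports a solution of (1) and has connected, simply connected boundary must be a geodesic ball.

### New results

**Theorem A.** *Let $d\ge2$, $p>1$, $0<\alpha<\min\{1,p-1\}$ and $\pi/2\le R_1<R_2\le\pi$. For every sufficiently small $\varepsilon>0$ there are $R\in(R_1,R_2)$ and a sequence of non-round balls, converging to $B_R$ in $C^{2,\alpha}$, on which (1) is solvable with $f(u)=(u^p-u)/\varepsilon$.*

Taking $R_1$ close to $\pi$ gives Theorem 1.1 of [RSW], now including critical and supercritical $p$ and all small $\varepsilon$. Taking $R_2$ close to $\pi/2$ gives non-round balls arbitrarily close to a hemisphere. By [KP], the bound $\pi/2$ cannot be lowered.

**Theorem B.** *Let $d\ge3$. There is $\lambda_*=\lambda_*(d)>2(d+1)$ such that (1) is solvable on a smooth non-round ball of $\mathbb S^d$ in each of the following cases.*

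1. *$f(u)=1+\lambda u$ with $0\le\lambda<\lambda_*$, and in particular $f\equiv1$. For each such $\lambda$ there are uncountably many pairwise non-congruent domains.*
2. *$f(u)=\lambda u$, for every $\lambda>\lambda_*$ sufficiently close to $\lambda_*$.*
3. *$f=sg$, where $g$ is any smooth function with $g(0)>0$ and $s>0$ is sufficiently small.*

The boundaries are diffeomorphic to $\mathbb S^{d-1}$, so the question in [BS] has a negative answer for every $d\ge3$. By [EM], no such domains exist in $\mathbb S^2$ for the nonlinearities in cases 1 and 2.

### Methods

Theorem A is proved by bifurcation from radial solutions with a layer near the boundary. Layered solutions on large caps are known [BW]; we derive what we need by shooting.

For Theorem B we take a geodesic ball and a tube around a great $\mathbb S^{d-2}$ that almost touch along a $(d-2)$-sphere. We join them by a neck whose cross-section is the planar solution of Hauswirth, Hélein and Pacard [HHP]. The ball plugs the hole of the tube, so the result is contractible. The general scheme follows gluing constructions for constant mean curvature hypersurfaces [Ka, Bu]. Encoding the domain and the function in a single unknown is an idea used in [FMW2].

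## 2. Preliminaries

Write points of $\mathbb S^d$ as $(x_1,x_2,y)\in\mathbb R\times\mathbb R\times\mathbb R^{d-1}$. The group $G=\mathbb Z_2\times O(d-1)$ acts on $(x_2,y)$. All domains, functions and vector fields on $\mathbb S^d$ below are $G$-invariant. Put
$$B_R=\{x_1>\cos R\},\qquad T_t=\{x_1^2+x_2^2<\sin^2t\}.$$
On the ball, $r$ denotes the distance to $P=(1,0,0)$. On the tube, it denotes the distance to $\{x_1=x_2=0\}$. For radial functions $\Delta u=u''+Hu'$, where $H=J'/J$ and
$$\begin{aligned}
\text{ball:}&\quad J=\sin^{d-1}r, & -H'&=\frac{d-1}{\sin^2r}, & P_k&=\frac{k(k+d-2)}{\sin^2r},\\
\text{tube:}&\quad J=\sin r\cos^{d-2}r, & -H'&=\frac1{\sin^2r}+\frac{d-2}{\cos^2r}, & P_k&=\frac{k^2}{\sin^2r}.
\end{aligned}$$
On the $k$-th angular mode, $\Delta$ acts as $\partial_r^2+H\partial_r-P_k$. On the ball, the invariant spherical harmonics form a line in each even degree $k$, and there are none of odd degree. On the tube the invariant modes are $\cos k\theta$, $k\ge0$, where $\theta=\arg(x_1+ix_2)$.

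### Deformations

Let $\Omega_0$ be a smooth domain. Let $u_0\in C^{3,\alpha}(\overline\Omega_0)$ be positive in $\Omega_0$, with $u_0=0$ and $\nabla u_0\ne0$ on $\partial\Omega_0$. Choose a smooth vector field $V$ equal to $\nabla u_0/|\nabla u_0|^2$ on $\partial\Omega_0$. For small $\phi\in C^{2,\alpha}(\overline\Omega_0)$ define
$$\Phi(x)=\exp_x(-\phi V),\qquad \Omega=\Phi(\Omega_0),\qquad u\circ\Phi=u_0+(1-Vu_0)\phi. \tag{2}$$
Then $u=0$ on $\partial\Omega$. Set
$$\mathcal N(\phi)=\Big((\Delta u+f(u))\circ\Phi,\ -|\nabla u|\circ\Phi\big|_{\partial\Omega_0}\Big)\in C^{0,\alpha}(\overline\Omega_0)\times C^{1,\alpha}(\partial\Omega_0).$$
Computing in the metric pulled back by $\Phi$, the first component is a function of $x$ and the 2-jet of $\phi$. The second is a function of $x$ and the 1-jet. Hence $\mathcal N$ is $C^1$ if $f\in C^{1,\alpha'}_{\rm loc}$ for some $\alpha'>\alpha$.

Along the path $s\phi$ we have $\partial_s\Phi=-\phi V$ and $\partial_su=\phi$ at $s=0$. Therefore
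$$D\mathcal N(0)\phi=\big(\mathcal L\phi-(VE_1)\phi,\ \mathcal B\phi\big), \tag{3}$$
where $\nu$ is the outer normal and
$$E_1=\Delta u_0+f(u_0),\quad \mathcal L=\Delta+f'(u_0),\quad \mathcal B=\partial_\nu+\kappa,\quad \kappa=V|\nabla u_0|.$$
The Robin operator $(\mathcal L,\mathcal B)$ is Fredholm of index zero on invariant functions.

If $u_0=u(r)$ is an exact radial solution on a ball or tube, then $E_1=0$ and
$$(u')''+H(u')'+(f'(u)+H')u'=0,\qquad \kappa=-u''/u'\ \text{ on the boundary}. \tag{4}$$

## 3. Proof of Theorem A

Put $h=\sqrt\varepsilon$ and $f(u)=(|u|^{p-1}u-u)/h^2$. Fix $R_1<r_1<r_2<R_2$. Constants $c,C>0$ are independent of $h$. Let $W$ be the positive solution of $W''=W-W^p$ on $\mathbb R$ with $W(\pm\infty)=0$, $W(0)=1$ and $W'(0)>0$.

### Step 1. Radial solutions

For $a\in(0,1)$ let $u_a(r)$ be the regular radial solution with $u_a(0)=a$. While $u_a<1$ we have $(Ju_a')'>0$, and $1/J$ is not integrable at $\pi$. So $u_a$ increases and reaches $1$, with positive slope, at a radius $\tau(a)<\pi$. The function $\tau$ is continuous, and $\tau(a)\to\pi$ as $a\to0$.

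Where $\frac12\le u_a<1$, the positive function $v=1-u_a$ satisfies $-h^2\Delta v\ge cv$. Any domain inside this region therefore has first Dirichlet eigenvalue at least $c/h^2$. In particular $\tau(1/2)\to0$ as $h\to0$. For small $h$ we can thus choose a compact interval $I_h\subset(0,\frac12)$ with $\tau(I_h)=[r_1,r_2]$.

Let $a\in I_h$, and define $\tau'<\tau=\tau(a)$ by $u_a(\tau')=\frac12$. The same eigenvalue bound gives $\tau-\tau'\le Ch$. On $B_{\tau'}$ we have $h^2\Delta u_a\ge(1-2^{1-p})u_a$. For a small fixed $c$, the function $\frac12\exp(c(\cos\tau'-\cos r)/h)$ satisfies the reverse inequality. By comparison,
$$u_a(r)\le Ce^{-c(\tau-r)/h}\qquad(0\le r\le\tau). \tag{5}$$
ODE compactness and (5) give $u_a(\tau+hx)\to W(x)$ in $C^2_{\rm loc}(\mathbb R)$, uniformly in $a\in I_h$.

The energy $\mathcal E=\frac{h^2}2u_a'^2-\frac12u_a^2+\frac1{p+1}|u_a|^{p+1}$ satisfies
$$\mathcal E'=-(d-1)h^2\cot r\;u_a'^2\ge0\qquad(r\ge\pi/2).$$
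By (5), $\mathcal E(\pi/2)\ge-Ce^{-c/h}$. By the convergence to $W$, the increase of $\mathcal E$ over $[\tau-h,\tau]$ is at least $ch$. So $\mathcal E\ge ch$ for $r\ge\tau$, and hence $u_a'^2\ge c/h$ wherever $r\ge\tau$ and $0\le u_a\le1$.

The only critical point of $W$ is a nondegenerate maximum. Consequently $u_a$ has one maximum and then decreases to a first zero $R(a)$, with
$$R(a)=\tau(a)+O(\sqrt h)\in(R_1,R_2),\qquad u_a'(R(a))<0,\qquad (R(a)-\tau(a))/h\to\infty.$$
Thus $R(a)$ is continuous, and $u_a'$ has exactly one zero in $(0,R(a))$. By monotonicity, $u_a$ is uniformly small on the part of $[0,R(a)]$ where $|r-\tau|/h$ is large.

### Step 2. An eigenvalue changes sign

Take $\Omega_0=B_{R(a)}$ and $u_0=u_a$. Since $f(0)=0$, we have $\kappa=(d-1)\cot R(a)$, which is bounded. For $k\ge1$ consider the Sturm–Liouville problem in $L^2(J\,dr)$ with quadratic form
$$Q_k(\varphi)=\int_0^{R}\big(\varphi'^2+(P_k-f'(u_a))\varphi^2\big)J\,dr+\kappa J(R)\varphi(R)^2,\qquad R=R(a).$$
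Its lowest eigenvalue $\Lambda_k(a)$ is continuous in $a$. All its eigenvalues increase strictly with $k$. By (4), $u_a'$ is an eigenfunction for $k=1$ with eigenvalue $0$. It has one interior zero, so $0$ is the second eigenvalue. Hence for $k\ge2$ every eigenvalue other than $\Lambda_k$ is positive.

Let $-\sigma_0$ be the bottom of the spectrum of $-\partial_x^2+1-pW^{p-1}$. Testing with $W$ shows $\sigma_0>0$. Fix $m$ with $\sin r_2<m/\sqrt{\sigma_0}<\sin r_1$, and choose even integers $\ell=\ell(h)$ with $h\ell\to m$. We claim that, for small $h$,
$$\Lambda_\ell(a)<0\ \text{ if }\tau(a)=r_1,\qquad \Lambda_\ell(a)>0\ \text{ if }\tau(a)=r_2. \tag{6}$$

When $\tau(a)=r_i$, use the variable $x=(r-r_i)/h$. On compactly supported functions, $hQ_\ell/J(r_i)$ converges to
$$q_i(\psi)=\int_{\mathbb R}\psi'^2+\Big(\frac{m^2}{\sin^2r_i}+1-pW^{p-1}\Big)\psi^2.$$
The form $q_1$ takes negative values, which gives the first inequality. The form $q_2$ is positive definite.

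Suppose the second inequality fails along a sequence $h\to0$. Choose $\varphi$ with $Q_\ell(\varphi)\le0$ and $h^{-1}\int(h^2\varphi'^2+\varphi^2)J=1$. Then $\varphi(R)$ is bounded, so the boundary term of $hQ_\ell$ is $O(h)$. A subsequence of the rescaled functions converges weakly in $H^1_{\rm loc}$ to some $\psi\in H^1(\mathbb R)$. Since $u_a$ is uniformly small for large $|x|$,
$$1-O(h)\le h^{-1}\int pu_a^{p-1}\varphi^2J\longrightarrow J(r_2)\int pW^{p-1}\psi^2.$$
So $\psi\ne0$. Lower semicontinuity gives $q_2(\psi)\le0$, a contradiction. This proves (6).

### Step 3. Bifurcation

Fix any sufficiently small $h$. By (6) there is a compact interval $I\subset I_h$ such that $\Lambda_\ell$ has opposite signs at its ends, and $|\Lambda_\ell|$ is so small on $I$ that $\Lambda_{\ell-1}<0<\Lambda_{\ell+1}$ there. Let $\psi_a$ be the $L^2$-normalized invariant eigenfunction in mode $\ell$ with eigenvalue $\Lambda_\ell(a)$, chosen continuously in $a$.

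Take for $V$ a radial cutoff of $\partial_r/u_a'(R(a))$. Consider the following system for $(\phi,c,b)\in C^{2,\alpha}\times\mathbb R^2$:
$$\mathcal N_a(\phi)=(b\psi_a,-c),\qquad \phi(P)=0,\qquad \int\phi\psi_a=s. \tag{7}$$
For $s=0$ it has the solution $(0,|u_a'(R(a))|,0)$. The linearization there is
$$(\phi,\dot c,\dot b)\mapsto\Big(\mathcal L\phi-\dot b\psi_a,\ \mathcal B\phi+\dot c,\ \phi(P),\ \int\phi\psi_a\Big),$$
which has index zero. To see that it is injective, decompose an element of the kernel into modes.

- The radial part is a regular solution of a homogeneous ODE and vanishes at $P$. So it is zero, and $\dot c=0$.
- Testing with $\psi_a$ gives $\dot b=0$.
- The remaining modes have even degree $k\ge2$. They vanish by Step 2, the choice of $I$, and orthogonality to $\psi_a$.

After radial rescaling to a fixed ball, the system and its derivative depend continuously on $a$. The implicit function theorem solves (7) for $a\in I$ and $|s|<s_0$. The solution and its $s$-derivative are continuous in $(a,s)$. At $s=0$ that derivative is $(\psi_a,0,-\Lambda_\ell(a))$. Thus, uniformly in $a\in I$,
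$$\phi=s\psi_a+o(s),\qquad b=-s\Lambda_\ell(a)+o(s).$$

For each small $s\ne0$, the intermediate value theorem gives $a_s\in I$ with $b=0$. Then (2) solves (1). Indeed, $u\circ\Phi$ vanishes on the boundary and is $C^1$-close to $u_{a_s}$, so it is positive.

The function $\psi_a$ does not vanish identically on the boundary, since otherwise its Cauchy data would vanish. So $\partial\Omega$ is a nonconstant radial graph. A $G$-invariant geodesic ball is centred at $\pm P$, so $\Omega$ is not a geodesic ball. Finally, let $s\to0$ along a sequence for which $a_s$ converges. This proves Theorem A. ∎

## 4. A ball and a tube that touch

From now on $d\ge3$, and $\alpha\in(0,1)$ is fixed.

For $\lambda\ge0$ let $w$ be the regular radial solution of $\Delta w+\lambda w=0$ with $w(0)=1$, on the tube or on the ball. If $\lambda>0$, then $w$ decreases to a first zero, because $1/J$ is not integrable at the far endpoint. Call this zero $t_\lambda$ for the tube and $R_\lambda$ for the ball. Both are continuous in $\lambda$ and decrease strictly to $0$. Set $t_0=\pi/2$ and $R_0=\pi$.

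For $\lambda=2(d+1)$, the function $w$ is a multiple of $\frac2{d+1}-\sin^2r$ on the tube and of $\cos^2r-\frac1{d+1}$ on the ball. So $t_\lambda+R_\lambda>\pi/2$ for this $\lambda$. We define $\lambda_*>2(d+1)$ by
$$t_{\lambda_*}+R_{\lambda_*}=\pi/2.$$

**Lemma 1.** *There are families of nonlinearities $f(u)=\mu+\lambda u$ and radii $t,R>0$, continuous in $\gamma\in[0,\gamma_0]$ and with $t+R=\pi/2-\gamma$, of each of the following two kinds:*

1. *$\lambda\in[0,\lambda_*)$ is any fixed number, and $\mu>0$ is strictly monotone in $\gamma$;*
2. *$\mu=0$, and $\lambda$ increases strictly from $\lambda_*$.*

*For these families, $\Omega_-=T_t$ and $\Omega_+=B_R$ carry radial solutions $u_\pm$ of (1) with $|\nabla u_\pm|=1$ on the boundary. The associated operators $(\mathcal L,\mathcal B)$ have no invariant kernel.*

*Proof.* **Existence.** For the second kind, define $\lambda$ by $t_\lambda+R_\lambda=\pi/2-\gamma$ and normalize the first eigenfunctions.

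For the first kind, consider the positive Dirichlet solution of $\Delta v+\lambda v=-1$ on the tube or ball of radius $r$, with $r<t_\lambda$ or $r<R_\lambda$ respectively. By Green's formula its boundary slope is
$$c(r)=\frac1{J(r)w(r)}\int_0^rJw,\qquad\text{so that}\qquad c'=1+\lambda c^2-Hc.$$
We have $c'>0$ near $0$, and $c''=-H'c>0$ at any zero of $c'$. Hence $c'>0$ throughout. Also $c\to\infty$ at the right endpoint, where $Jw\to0$.

So each $c>0$ determines radii $t(c)$ and $R(c)$ with this slope. Their sum increases from $0$ to $t_\lambda+R_\lambda>\pi/2$. Choose $c$ so that the sum is $\pi/2-\gamma$, and put $\mu=1/c$ and $u_\pm=v/c$.

**The tube is thin.** We claim that
$$\sin^2t\le\frac3{d+1}. \tag{8}$$
It suffices to treat $\gamma=0$. If $\lambda\ge2(d+1)$, then $\sin^2t\le\sin^2t_\lambda\le\frac2{d+1}$. Let $\lambda<2(d+1)$ and suppose (8) fails. On the tube, $w$ is nonincreasing and $d\ge3$, so
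$$c\ge\frac1{J(t)}\int_0^tJ\ge\frac{\tan t}2.$$
On the ball we have $\cos^2R=\sin^2t>\frac3{d+1}$. By the maximum principle, $c$ is at most the slope for $\lambda=2(d+1)$, which equals $-w'/(\lambda w)$ for that $\lambda$. Hence
$$c\le\frac{\sin R\cos R}{(d+1)\cos^2R-1}<\frac{\sin t\cos t}2<\frac{\tan t}2.$$
This contradiction proves (8).

**Nondegeneracy.** Let $\varphi\not\equiv0$ be the radial factor of the $k$-th mode of an element of the kernel. It has no interior zero, because $\lambda$ is at most the first Dirichlet eigenvalue of $\Omega_\pm$. Also $u=u_\pm$ satisfies $u'<0$ for $r>0$. By (4),
$$\big(J(\varphi'u'-\varphi u'')\big)'=J(P_k+H')\varphi u',$$
and $J(\varphi'u'-\varphi u'')$ vanishes at both endpoints. It therefore suffices to show that $P_k+H'$ has a strict sign.

On the ball this holds because $k\ne1$. On the tube,
$$\sin^2r\,(P_k+H')=k^2-1-(d-2)\tan^2r.$$
This is negative for $k=0,1$, since $d\ge3$. It is positive for $k\ge2$ and $r<t$, by (8). ∎

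For example, if $d=3$ and $\lambda=\gamma=0$, then $R$ is the positive root of $R=\sin2R$.

In the rest of the paper $\gamma>0$ is small, and constants are independent of $\gamma$.

## 5. The approximate solution

### Coordinates

Given $\vartheta\in[t,t+\gamma]$, define $z=X+iY$ by
$$(x_1,x_2,|y|)=\Big(\frac{\sin(\vartheta+X)}{\cosh Y},\ \tanh Y,\ \frac{\cos(\vartheta+X)}{\cosh Y}\Big).$$
On a fixed small disc about $z=0$, invariant functions are the functions of $z$ that are even in $Y$. For these,
$$|\nabla v|=\cosh Y\,|\nabla_0v|,\qquad \Delta v=\cosh^2Y\,\Delta_0v+b\cdot\nabla_0v. \tag{9}$$
Here $\nabla_0$ and $\Delta_0$ are Euclidean, and $b$ is a smooth vector field.

The boundary of $\Omega_\pm$ meets the real axis at $q_\pm=\pm\gamma_\pm$, where $\gamma_-=\vartheta-t$ and $\gamma_++\gamma_-=\gamma$. Changing $\vartheta$ only translates $z$. We extend $u_\pm$ slightly beyond $\overline\Omega_\pm$ by solving the radial ODE.

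### Green functions

There are functions $\Gamma_\pm$ on $\overline\Omega_\pm$, smooth away from $z=q_\pm$ and satisfying $\mathcal L\Gamma_\pm=0$ and $\mathcal B\Gamma_\pm=0$ there, such that near $q_\pm$
$$\Gamma_\pm=-\log|z-q_\pm|+A_\pm+v_\pm,\qquad|\nabla^kv_\pm|\le C_k|z-q_\pm|^{1/2-k}. \tag{10}$$
The constants $A_\pm$ are bounded and independent of $\vartheta$.

To construct them, let $\Gamma^0$ be $-\log|z-q_\pm|$ times a cutoff centred at $q_\pm$. By (9), $\mathcal L\Gamma^0=O(|z-q_\pm|^{-1})\in L^{4/3}$. The normal derivative of $\log|z-q|$ is smooth along any smooth curve through $q$. Hence $\mathcal B\Gamma^0$ is a smooth function plus a smooth multiple of the logarithm, and so is the trace of a $W^{1,4/3}$ function.

By Lemma 1 and $L^p$ theory, both errors are removed by an invariant correction that is bounded in $W^{2,4/3}$. Near $q_\pm$ the correction is a function of two variables, so it is $C^{1/2}$. Let $A_\pm$ be its value at $q_\pm$. Schauder estimates on dyadic half-annuli then give (10).

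We extend $\Gamma_\pm$ slightly across $\partial\Omega_\pm$ using Seeley's reflection [See] in normal coordinates. Near $q_\pm$ we keep the logarithm and extend only $v_\pm$. This preserves (10).

### The neck

The model from [HHP] is
$$z=\zeta+\sinh\zeta,\qquad U(z)=\operatorname{Re}\cosh\zeta,\qquad|\operatorname{Im}\zeta|<\pi/2.$$
The strip is mapped conformally onto $\mathcal H=\{|Y|<\pi/2+\cosh X\}$. The function $U$ is positive and harmonic in $\mathcal H$, even in $X$ and in $Y$, and zero on $\partial\mathcal H$. Moreover
$$\omega:=U_X-iU_Y=\tanh(\zeta/2)$$
maps $\mathcal H$ conformally onto the unit disc. In particular $|\nabla_0U|=1$ on $\partial\mathcal H$.

For large $|z|$ with $|\arg z|<2\pi/3$, the equation $\zeta=\log(2z-2\zeta+e^{-\zeta})$ gives $\zeta=\log2z+O(|z|^{-1}\log|z|)$. Also $U=\operatorname{Re}(z-\zeta+e^{-\zeta})$. By symmetry, each of the two ends of $U$ extends harmonically to the far part of the sector $|\arg(\pm z)|<2\pi/3$, with
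$$U=\pm X-\log|2z|+O(|z|^{-1}\log|z|). \tag{11}$$
This expansion can be differentiated. Put $U_\delta(z)=\delta U(z/\delta)$.

### Matching

By the intermediate value theorem, choose $\delta\in(0,\gamma)$ with $\gamma=2\delta\log(2/\delta)+\delta(A_++A_-)$. Then choose $\vartheta$ so that
$$\gamma_\pm=\delta\log(2/\delta)+\delta A_\pm. \tag{12}$$
Put $L=\log(1/\delta)$.

Fix $M_0$ large and $r_0$ small. Let $\rho$ be a smooth weight equal to $(\delta^2+|z|^2)^{1/2}$ for $|z|\le r_0$. Elsewhere it is comparable to $1$, with bounded derivatives. We write $v=\mathcal O(a)$ if $|\nabla^kv|\le C_k\,a\,\rho^{-k}$ for all $k\ge0$. For functions on a boundary, the derivatives are tangential.

Let $D_\pm=\{M_0\delta\le|z|\le r_0,\ \pm X\ge0\}$. These two half-annuli are always treated separately. Let $\chi=\mathcal O(1)$ be a radial cutoff equal to $1$ for $|z|\le\delta^{2/3}$ and to $0$ for $|z|\ge2\delta^{2/3}$. Define
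$$u_0=\begin{cases}U_\delta&\text{in }\delta\overline{\mathcal H}\cap\{|z|\le M_0\delta\},\\ \chi U_\delta+(1-\chi)(u_\pm+\delta\Gamma_\pm)&\text{in }D_\pm,\\ u_\pm+\delta\Gamma_\pm&\text{near }\overline\Omega_\pm,\text{ outside }\{|z|<r_0\}.\end{cases}$$
Let $\Omega_0=\{u_0>0\}$.

For $|z|\ge\delta^{2/3}$ in $D_\pm$, Taylor's formula and (10) give
$$u_\pm=|X|-\gamma_\pm+\mathcal O(\rho^2),\qquad\Gamma_\pm=-\log|z|+A_\pm+\mathcal O(\rho^{1/2}+\delta L/\rho). \tag{13}$$
In this range $\delta\rho^{1/2}\le\rho^2$ and $L\le3\log(\rho/\delta)$. So by (11)–(13), the two functions being glued have the same expansion, and on all of $D_\pm$
$$u_0=|X|-\delta\log\frac{2|z|}\delta+\mathcal O\Big(\rho^2+\frac{\delta^2}\rho\log\frac\rho\delta\Big). \tag{14}$$
In particular,
$$u_0=|X|+\mathcal O(\eta\rho),\qquad\text{where }\eta:=\rho+(\delta/\rho)^{1/2}\text{ is small on }D_\pm. \tag{15}$$

We also have $u_0\le-\delta$ on $D_\pm\cap\{X=0\}$. For $|z|\le2\delta^{2/3}$ this follows from (14). For larger $|z|$, note that points with $X=0$ have distance at least $\gamma_\pm$ from $\Omega_\pm$. Thus $u_\pm\le-\gamma_\pm+C\gamma_\pm^2$ there, and (12) and (13) give $u_0\le-\delta\log(2|z|/\delta)+C\delta\le-\delta$.

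Together with (15), this shows that in $D_\pm$ the boundary $\partial\Omega_0$ consists of graphs
$$|X|=k_\pm(Y),\qquad k_\pm\ge\delta/2,\qquad k_\pm=\mathcal O(\eta\rho),\qquad\text{on which }\kappa=\mathcal O(\eta/\rho). \tag{16}$$
Hence $\Omega_0$ is a smooth embedded domain. As $\gamma\to0$, the pair $(\Omega_0,u_0)$ converges smoothly, away from $z=0$, to the touching tube and ball.

**Lemma 2.** *$\overline\Omega_0$ is diffeomorphic to the closed $d$-ball.*

*Proof.* Project $\mathbb S^d$ to the closed unit disc by $(x_1,x_2,y)\mapsto x=(x_1,x_2)$. The tube is the preimage of a concentric disc. The ball is the preimage of a segment cut off by a chord. The set $\overline\Omega_0$ is the preimage of small perturbations of these two sets, joined by one band.

That planar region is one side of a single smooth embedded arc, which meets the unit circle transversally at its endpoints. Some diffeomorphism $\psi$ of the closed disc therefore maps the region onto a half-disc. The map
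$$(x,y)\mapsto\Big(\psi(x),\ y\sqrt{\tfrac{1-|\psi(x)|^2}{1-|x|^2}}\Big)$$
is a diffeomorphism of $\mathbb S^d$, since the quotient extends to a smooth positive function on the closed disc. It takes $\overline\Omega_0$ onto a closed hemisphere. ∎

**Lemma 3.** *The errors $E_1=\Delta u_0+f(u_0)$ in $\Omega_0$ and $E_2=1-|\nabla u_0|$ on $\partial\Omega_0$ satisfy*
$$\rho E_1,\ E_2=\mathcal O\big(L^2\min\{\rho,\delta^2\rho^{-2}\}\big).$$
*In particular, $\rho E_1$ and $E_2$ are $\mathcal O(\delta^{1/2})$, and also $\mathcal O(\delta^{4/3}L^2/\rho)$.*

*Proof.* **The region $|z|\le2\delta^{2/3}$.** Here $u_0=U_\delta+\mathcal O(L\rho^2)$, by (11) and (14), since the difference vanishes for $|z|\le\delta^{2/3}$. As $\Delta_0U_\delta=0$, (9) gives $E_1=\mathcal O(L)$.

The function $|\nabla_0U_\delta|-1$ vanishes where $U_\delta=0$. Near the boundary it therefore equals $U_\delta\cdot\mathcal O(1/\rho)$. On $\partial\Omega_0$ we have $U_\delta=\mathcal O(L\rho^2)$. Hence $E_2=\mathcal O(L\rho)$.

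**The remaining region.** Since $f$ is affine, $E_1=\delta\mathcal L\Gamma_\pm$. The function $\mathcal L\Gamma_\pm=\mathcal O(\rho^{-2})$ vanishes identically on $\Omega_\pm$. This part of $\Omega_0$ lies within distance $C\delta L$ of $\Omega_\pm$. Hence $E_1=\mathcal O(\delta^2L\rho^{-3})$.

Let $\kappa_\pm$ be the Robin coefficient of $\Omega_\pm$. Near the boundary,
$$|\nabla u_\pm|=1+\kappa_\pm u_\pm+u_\pm^2\,\mathcal O(1),\qquad|\nabla u_0|=|\nabla u_\pm|-\delta\,\partial_r\Gamma_\pm+\mathcal O(\delta^2\rho^{-2}).$$
On $\partial\Omega_0$ we have $u_\pm=-\delta\Gamma_\pm=\mathcal O(\delta L)$, so
$$E_2=\delta(\partial_r\Gamma_\pm+\kappa_\pm\Gamma_\pm)+\mathcal O(\delta^2L^2\rho^{-2}).$$
The bracket is $\mathcal O(1/\rho)$ and vanishes where $u_\pm=0$. It therefore equals $u_\pm\cdot\mathcal O(\rho^{-2})$, which is $\mathcal O(\delta L\rho^{-2})$ on $\partial\Omega_0$. ∎

## 6. The linear estimate

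Let $\|\cdot\|_{k,\alpha}$ be the Hölder norms on $\overline\Omega_0$ and $\partial\Omega_0$ for the intrinsic metric $\rho^{-2}g_{\mathbb S^d}$. By (16), this manifold with boundary is covered by ball and half-ball charts of uniform size, with uniform bounds. Local Schauder estimates therefore hold uniformly. Put
$$\|(F_1,F_2)\|_*=\|\rho^2F_1\|_{0,\alpha}+\|\rho F_2\|_{1,\alpha}.$$
In this section $\mathcal L=\Delta+\lambda$ and $\mathcal B$ are the operators associated with $(\Omega_0,u_0)$.

**Proposition 4.** *Let $\sigma=1/10$. For small $\gamma$ and all invariant $\phi\in C^{2,\alpha}(\overline\Omega_0)$,*
$$\|\phi\|_{2,\alpha}\le\delta^{-\sigma}\|(\mathcal L\phi,\mathcal B\phi)\|_*.$$
*Since its index is zero, $(\mathcal L,\mathcal B)$ is invertible.*

*Proof.* Otherwise there are a sequence $\gamma\to0$ and functions $\phi$ with
$$\|\phi\|_{2,\alpha}=1,\qquad\|(\mathcal L\phi,\mathcal B\phi)\|_*\le\delta^\sigma.$$
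By the Schauder estimates, $\sup|\phi|\ge c>0$. We show that $\sup|\phi|\to0$ along a subsequence.

We use the following removability fact. Suppose a bounded function solves a homogeneous Robin problem with smooth coefficients away from a compact submanifold of codimension two. Then it solves the problem everywhere. Indeed, logarithmic cutoffs $\chi_j$ of the submanifold satisfy $\int|\nabla\chi_j|^2\to0$. Testing with $\chi_j^2$ times the solution shows that the solution lies in $H^1$. The weak formulation then passes to the limit.

**Step 1: away from the neck.** A subsequence converges, away from $z=0$, to bounded invariant solutions of the homogeneous Robin problems on the limiting tube and ball. By removability and Lemma 1, these vanish. So for each $M$, $\phi\to0$ uniformly outside $\{|z|<1/M\}$.

**Step 2: in the neck.** A subsequence of $\phi(\delta z)$ converges locally on $\overline{\mathcal H}$ to a bounded harmonic function $\phi_\infty$, even in $Y$. On $\partial\mathcal H$ the limiting Robin coefficient is $-\partial_\nu|\omega|=-|\omega'|$.

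In the coordinate $\omega$, the function $\phi_\infty$ is thus harmonic in the unit disc and satisfies $\partial_\nu\phi_\infty=\phi_\infty$ on the circle, except at $\pm1$. By removability and Fourier series, it is a linear combination of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Evenness gives $\phi_\infty=\beta U_X$ for some $\beta\in\mathbb R$.

**Step 3: $\beta=0$.** Let $Z=\partial_Xu_0$ in $\overline\Omega_0\cap\{|z|\le r_0\}$. The factor $\cosh Y$ in (9) does not depend on $X$, so
$$\mathcal LZ=\partial_XE_1-(\partial_Xb)\cdot\nabla_0u_0,\qquad\mathcal BZ=-(\partial_X-ZV)|\nabla u_0|=(\partial_X-ZV)E_2.$$
The field $\partial_X-ZV$ annihilates $u_0$ on $\partial\Omega_0$, so it is tangent there. Lemma 3 gives
$$|\mathcal LZ|\le C(1+\delta^{1/2}\rho^{-2}),\qquad|\mathcal BZ|\le C\delta^{1/2}\rho^{-1}. \tag{17}$$

Let $\chi_0$ be a fixed radial cutoff supported in $|z|<r_0$ and equal to $1$ near $0$. Put $\Psi=\chi_0Z\log\rho$. Each of $\sup|\Psi|$, $\int_{\Omega_0}\rho^{-2}$ and $\int_{\partial\Omega_0}\rho^{-1}$ is $O(L)$. Green's formula therefore gives
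$$\int_{\Omega_0}\phi\,\mathcal L\Psi-\int_{\partial\Omega_0}\phi\,\mathcal B\Psi=\int_{\Omega_0}\Psi\,\mathcal L\phi-\int_{\partial\Omega_0}\Psi\,\mathcal B\phi=O(L^2\delta^\sigma)\to0.$$

Expand the left side. The terms with derivatives of $\chi_0$ tend to zero by Step 1. By (17), the terms containing $\mathcal LZ$ or $\mathcal BZ$ are bounded by
$$CL^2\delta^{1/2}+C\int|\phi|\,|\log\rho|.$$
This tends to zero by Step 1 and dominated convergence. What remains is
$$\int_{\Omega_0}\chi_0\phi\,\big(2\nabla Z\cdot\nabla\log\rho+Z\Delta\log\rho\big)-\int_{\partial\Omega_0}\chi_0\phi\,Z\,\partial_\nu\log\rho\longrightarrow0. \tag{18}$$

By (15), (16) and $\Delta_0\log\rho=2\delta^2\rho^{-4}$, the two integrands are $O(\eta\rho^{-2})$ and $O(\eta\rho^{-1})$ on $D_\pm$. So the region $M\delta\le|z|\le1/M$ contributes $O(M^{-1/2})$ to (18). The region $|z|\ge1/M$ contributes $o(1)$, by Step 1.

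In the region $|z|\le M\delta$, rescale by $\delta$ and put $l=\frac12\log(1+|z|^2)$. Up to a positive factor, the limiting volume of the orbit $z=0$, its contribution converges to
$$\beta\Big(\int_{\mathcal H\cap\{|z|<M\}}\operatorname{div}_0(U_X^2\nabla_0l)-\int_{\partial\mathcal H\cap\{|z|<M\}}U_X^2\,\partial_\nu l\Big)=\frac{\beta M}{1+M^2}\int_{\mathcal H\cap\{|z|=M\}}U_X^2.$$
By (11), this tends to $2\pi\beta$ as $M\to\infty$. So (18) forces $\beta=0$.

**Step 4: the intermediate region.** On $\mathcal A_\pm=\overline\Omega_0\cap D_\pm\cap\{M\delta\le|z|\le1/M\}$ put
$$\theta=\arg(\pm z),\qquad e=|z|^\sigma+(\delta/|z|)^\sigma,\qquad\Theta=1-e\cos(\sigma\theta/2).$$
Then $|z|^2\Delta_0\Theta=-\frac34\sigma^2e\cos(\sigma\theta/2)$. By (16), on $\partial\Omega_0$ we have $|\theta|=\pi/2+O(\eta)$, and $\nu$ is within $O(\eta)$ of the direction of increasing $|\theta|$. Hence
$$-\rho^2\mathcal L\Theta\ge ce-C\eta,\qquad\rho\,\mathcal B\Theta\ge ce-C\eta.$$
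Both $e$ and $\eta/e$ are uniformly small when $M$ is large, and $e\ge\delta^{\sigma/2}$. Fix $M$ so large that
$$\tfrac12\le\Theta\le1,\qquad-\rho^2\mathcal L\Theta\ge c\,\delta^{\sigma/2},\qquad\rho\,\mathcal B\Theta\ge c\,\delta^{\sigma/2}.$$

Let $m=\max_{\mathcal A_\pm}|\phi|/\Theta$. Changing the sign of $\phi$ if necessary, $\phi-m\Theta$ attains the maximum value $0$ at some point. If this point lies on one of the two circular arcs, then $m\to0$ by Steps 1–3. At an interior point we have $\mathcal L\phi\le m\mathcal L\Theta$. At any other point of $\partial\Omega_0$ we have $\mathcal B\phi\ge m\mathcal B\Theta$. Either inequality gives $cm\delta^{\sigma/2}\le\delta^\sigma$, so again $m\to0$.

Thus $\sup|\phi|\to0$, a contradiction. ∎

## 7. Proof of Theorem B

**Solving the equation.** In (2) take $V=\xi(|\nabla u_0|^2)\nabla u_0$, where $\xi$ is a fixed smooth function with $\xi(s)=1/s$ for $s\ge1/4$. Then $V=\mathcal O(1)$ and $u_0=\mathcal O(\rho)$. We seek a zero of $\mathcal F(\phi)=\mathcal N(\phi)+(0,1)$. By Lemma 3,
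$$\|\mathcal F(0)\|_*=\|(E_1,E_2)\|_*\le C\delta^{4/3}L^2,\qquad\|((VE_1)\phi,0)\|_*\le C\delta^{1/2}\|\phi\|_{2,\alpha}.$$
So (3) and Proposition 4 show that $D\mathcal F(0)$ is invertible, with inverse of norm at most $2\delta^{-1/10}$.

Near a point $x$, divide lengths, $u_0$ and $\phi$ by $\rho(x)$. Then $\rho(x)\mathcal F_1$ and $\mathcal F_2$ are smooth functions of position and of the 2-jet, respectively the 1-jet, of $\phi/\rho(x)$. Their derivatives are uniformly bounded while that jet is small. Since $\rho\ge\delta$, it follows that
$$\|D\mathcal F(\phi)-D\mathcal F(0)\|\le C\delta^{-1}\|\phi\|_{2,\alpha}\qquad\text{for }\|\phi\|_{2,\alpha}\le c\delta. \tag{19}$$

Consider the map $\phi\mapsto\phi-D\mathcal F(0)^{-1}\mathcal F(\phi)$ on the ball $\|\phi\|_{2,\alpha}\le\delta^{6/5}$. Its Lipschitz constant is at most $C\delta^{1/10}$. Its value at $0$ has norm at most $C\delta^{37/30}L^2=o(\delta^{6/5})$. It therefore has a fixed point $\phi$, and $\mathcal F(\phi)=0$. By (19), $D\mathcal F(\phi)$ is invertible.

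**Embeddedness.** The map $\Phi$ is $C^1$-close to the inclusion and moves points by $O(\delta^{6/5})=o(\delta)$. By (16), the two sides of $\overline\Omega_0$ in $D_+$ and $D_-$ are at distance at least $c\delta$. Near $\{|z|\le M_0\delta\}$ the domain is exactly $\delta\mathcal H$. So two points with the same image lie in a common chart, where $\Phi$ is injective. Hence $\Phi$ is an embedding, and $\overline\Omega$ is diffeomorphic to a closed ball by Lemma 2.

**Positivity.** Where $|\nabla u_0|\ge\frac12$ we have $Vu_0=1$, so $u\circ\Phi=u_0$. The remaining points lie in $\delta K$ for a fixed compact set $K\subset\mathcal H$, or in fixed compact subsets of $\Omega_\pm$. There $u_0\ge c\delta$, while $\phi=o(\delta)$. So $u>0$ in $\Omega$.

Thus $(\Omega,u)$ solves (1) with $f(u)=\mu+\lambda u$ and $|\nabla u|=1$ on $\partial\Omega$. The boundary is $C^{2,\alpha}$ and $\nabla u\ne0$ on it, so it is smooth by the free boundary regularity theorem of [KN]. As $\gamma\to0$, $\Omega$ converges in measure to the union of the touching tube and ball. Hence it is not a geodesic ball for small $\gamma$.

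**The three cases.** The second family in Lemma 1 gives case 2.

The first family gives case 1, with solution $u/\mu$. A positive solution of $\Delta v+\lambda v=-1$ forces $\lambda<\lambda_1(\Omega)$, so the Dirichlet solution is unique. Its boundary slope $1/\mu$ is therefore determined by $\Omega$. Since $\mu$ is strictly monotone in $\gamma$, different values of $\gamma$ give non-congruent domains.

For case 3, fix one solution with $\lambda=0$, and replace $f\equiv\mu$ by $f_\tau(v)=\mu\,g(\tau v)/g(0)$. Since $D\mathcal F(\phi)$ is invertible, the implicit function theorem gives a nearby solution $(\Omega_\tau,v_\tau)$ for all small $\tau>0$. It is still positive, and $\Omega_\tau$ is still a smooth non-round ball. Then $u=\tau v_\tau$ solves (1) with $f=sg$ and $s=\tau\mu/g(0)$. ∎
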